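\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ad}{\mathrm{Ad}\,}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{property}[theo]{Property}
\newenvironment{pf}{{\it Proof.}}{\hfill$\square$\vspace{3mm}}

\title{Classification of the pure state spaces of simple nuclear $\ZZ$-stable $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the pure state space of a unital separable simple nuclear $\ZZ$-stable $C^*$-algebra, with its weak$^*$ topology and transition probabilities, has the trace simplex as a complete invariant. Thus all UHF algebras and irrational rotation algebras share one pure state space, and all unital Kirchberg algebras share another. The UCT is not assumed.

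\hfill Mathematics Subject Classification: 46L30, 46L35
\end{abstract}

\section{Introduction}

For a $C^*$-algebra $A$, let $P(A)$ be the set of pure states with the weak$^*$ topology and $T(A)$ the set of tracial states. We say that $A$ and $B$ have {\em isomorphic pure state spaces}, and write $A\simeq B$, if there is a $*$-isomorphism $\Theta$ of $A^{**}$ onto $B^{**}$ such that $\om\mapsto\om\Theta$ is a homeomorphism of $P(B)$ onto $P(A)$. Such a homeomorphism preserves unitary equivalence and transition probabilities.

Kishimoto, Ozawa and Sakai \cite{KOS}, following \cite{Pow,FKK}, proved that all points of $P(A)$ are alike when $A$ is separable and simple. We ask how far $P(A)$ depends on $A$. The answer is known for a stronger and for a weaker structure than the topology. With the weak$^*$ {\em uniform} structure, transition probabilities and orientation, the pure states determine the algebra \cite{Shu}. With only the {\em Borel} structure and unitary equivalence, they do not distinguish any two separable nuclear algebras that are not of type I; this is due to Elliott \cite{Ell} for AF algebras and to Lupini \cite{Lup} in general. For the topology itself we prove the following, where $\ZZ$ is the Jiang--Su algebra and two pure states are orthogonal if their support projections are.

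\begin{theo}\label{T}
Let $A$ and $B$ be unital separable simple nuclear $\ZZ$-stable $C^*$-algebras. The following are equivalent.
\begin{enumerate}
\item $T(A)$ and $T(B)$ are affinely homeomorphic (both may be empty).
\item There is a homeomorphism of $P(A)$ onto $P(B)$ which preserves orthogonality in both directions.
\item $A\simeq B$.
\end{enumerate}
\end{theo}

In particular the UHF algebras, the irrational rotation algebras and $\ZZ$ all have isomorphic pure state spaces. So do all unital Kirchberg algebras, and these two spaces are different. Composing with an automorphism from \cite{KOS}, one can make the homeomorphism send any given pure state of $A$ to any given pure state of $B$, so that homogeneity holds across different algebras.

Continuity on $P(A)$, as opposed to uniform continuity, was studied by Akemann and Shultz \cite{AS}. It was shown in \cite{AAP2} that algebras such as ours admit continuous fields of operators which do not come from the algebra. Theorem \ref{T} says what is lost by admitting these fields: all of $K$-theory disappears, and exactly the traces remain. It may be compared with the classification of Cantor minimal systems up to orbit equivalence by their invariant measures \cite{GPS}. The implication $2\Rightarrow1$ does not use $\ZZ$-stability. We do not know whether $1\Rightarrow3$ needs it, nor whether a homeomorphism preserving only unitary equivalence detects the traces.

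The implication $3\Rightarrow2$ is clear. The proof of $1\Rightarrow3$ has three steps. For a central projection $e\in A^{**}$ put $P(A,e)=\{\om\in P(A)\mid\om(e)=1\}$. We write $(A,e)\simeq(B,f)$ if some $*$-isomorphism of $A^{**}e$ onto $B^{**}f$ induces a homeomorphism of $P(B,f)$ onto $P(A,e)$. The central support of a projection $r$ is denoted by $c(r)$.

The first step is to embed the Razak--Jacelon algebra $\WW$ in $\ZZ$ so that the two algebras have the same irreducible representations, with finitely many exceptions. Since the algebras $A\otimes\WW$ are classified by traces \cite{EGLN}, it then suffices to prove that the exceptions are negligible. That is the following property of $B=A\otimes X$, where $A$ is unital and $X$ is $\ZZ$ or $\WW$.

\begin{property}\label{A}
If $s\in X^{**}\subset B^{**}$ is the sum of the support projections of finitely many mutually inequivalent pure states of $X$, then $(B,1)\simeq(B,1-c(s))$.
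\end{property}

The second step reduces this to a homogeneity property for pure states with values in a $C^*$-algebra. Let $D$ and $E$ be separable $C^*$-algebras with $E$ unital. An {\em $E$-point} of $D$ is a projection $r\in D^{**}$ which is the infimum of a decreasing sequence of positive contractions in $D$, together with an identification of $E$ with a $C^*$-subalgebra of $D^{**}$ with unit $r$ such that
$$
rDr\subset E\subset Dr.
$$
The norm closure $\Hil_r$ of $Dr$ is then a Hilbert $E$-module with inner product $\xi^*\eta$. We call $\xi\in\Hil_r$ a {\em unit vector} if $\xi^*\xi=r$. We say that $r$ is {\em ample} if for every completely positive map $\sigma:D\to E$, all finite sets $\F\subset D$ and $S\subset\Hil_r$, and every $\eps>0$, there is a $\xi\in\Hil_r$ with
\begin{equation}\label{amp}
\|\xi^*a\xi-\sigma(a)\|<\eps\quad(a\in\F),\qquad\|\eta^*\xi\|<\eps\quad(\eta\in S).
\end{equation}

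\begin{property}\label{B}
If $E$ is nuclear and $r,r'$ are ample $E$-points of $D$, then there is an automorphism $\alpha$ of $D$ with $\alpha(r)=r'$.
\end{property}

To obtain \ref{A} from \ref{B} we enlarge $B$ by one new ample point, which leaves the old pure states undisturbed, and let this point absorb $s$. The plan is modelled on the absorption theorem of Giordano, Putnam and Skau \cite{GPS2}, and the enlargement uses the diffuse sequences of \cite{AAP2}. The third step is that every separable $C^*$-algebra has Property \ref{B}. Its proof is that of \cite{KOS}, carried over to Hilbert modules.

The three steps occupy sections 2, 3 and 4. The implication $2\Rightarrow1$ is proved in section 5. Functionals and homomorphisms are extended normally to the bidual without change of notation, and $C^{**}\subset D^{**}$ whenever $C\subset D$.

\section{Classification}

\begin{theo}\label{C}
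Let $A$ be a unital separable $C^*$-algebra such that $A\otimes\ZZ$ and $A\otimes\WW$ have Property \ref{A}. Then $A\otimes\ZZ\simeq A\otimes\WW$.
\end{theo}

All our homeomorphisms come from automorphisms or from the following lemma.

\begin{lem}\label{incl}
Let $B\subset D$ be $C^*$-algebras, and let $f\in B^{**}$ and $e\in D^{**}$ be central projections. Suppose that $x\mapsto xe$ is an isomorphism of $B^{**}f$ onto $D^{**}e$, and that $\chi(e)=1$ for every state $\chi$ of $D$ with $\chi|B\in P(B,f)$. Then each $\psi\in P(B,f)$ has a unique extension to a state $\tilde\psi$ of $D$, and $\psi\mapsto\tilde\psi$ is a homeomorphism onto $P(D,e)$. In particular $(B,f)\simeq(D,e)$.
\end{lem}
\begin{pf}
We have $e\le f$, and restriction is the bijection $P(D,e)\to P(B,f)$ induced by the isomorphism. It is continuous. A state $\chi$ with $\chi(e)=1$ is determined by $\chi|B$, so the extension is unique. If $\psi_\lambda\to\psi$ in $P(B,f)$, every weak$^*$ cluster point of $(\tilde\psi_\lambda)$ is a positive contractive extension of $\psi$, hence equals $\tilde\psi$.
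\end{pf}

\begin{lem}\label{WZ}
There are an embedding $\WW\subset\ZZ$ and a projection $e\in\WW^{**}$, central in $\ZZ^{**}$, such that $\ZZ e\subset\WW^{**}$ and the following hold. The complement of $e$ in $\ZZ^{**}$ is the sum of the central supports of two inequivalent pure states of $\ZZ$. The complement of $e$ in $\WW^{**}$ is the central support of one pure state of $\WW$.
\end{lem}
\begin{pf}
For $q\ge2$ and $p=q+1$ let $Z(q)$ be the algebra of $x\in C([0,1],M_q\otimes M_p)$ such that $x(0)=a(x)\otimes1$ and $x(1)=1\otimes b(x)$ for some $a(x)\in M_q$ and $b(x)\in M_p$. This is a prime dimension drop algebra \cite{JS}. Its subalgebra
$$
W(q)=\{x\in Z(q)\mid b(x)=a(x)\oplus0\}
$$
is one of Razak's building blocks \cite{Raz}.

Given $m\ge1$, put $t_i=i/(m+1)$ for $0\le i\le m+1$, and
$$
q'=q(1+mp),\qquad p'=p(1+mq)=q'+1,\qquad N=(1+mp)(1+mq).
$$
Let $u_1\le\dots\le u_N$ list the point $0$ exactly $1+mq$ times and each of $t_1,\dots,t_m$ exactly $p'$ times. Let $v_1\le\dots\le v_N$ list each of $t_1,\dots,t_m$ exactly $q'$ times and the point $1$ exactly $1+mp$ times. For $0\le i\le m$ we have
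$$
iq'<1+mq+ip'\le(i+1)q'.
$$
Hence $u_j=t_i$ implies $v_j\in\{t_i,t_{i+1}\}$, and each pair $(t_i,t_{i+1})$ occurs as some $(u_j,v_j)$. So the maps $\lambda_j(t)=(1-t)u_j+tv_j$ have slope at most $1/(m+1)$, their ranges cover $[0,1]$, and they send $(0,1)$ into $(0,1)$.

Put $R(x)=x(t_1)\oplus\dots\oplus x(t_m)$. The representation $x\mapsto\bigoplus_jx(u_j)$ is equivalent to $p'$ copies of $R\oplus a$, and $x\mapsto\bigoplus_jx(v_j)$ is equivalent to $q'$ copies of $R\oplus b$. Conjugating $\bigoplus_jx\circ\lambda_j$ by a suitable path of unitaries, we get a unital embedding $\phi:Z(q)\to Z(q')$ with
\begin{equation}\label{ends}
a\phi=R\oplus a,\qquad b\phi=R\oplus b.
\end{equation}
It maps $W(q)$ into $W(q')$. Iterate this, with $m=n$ at the $n$th step, to get inductive systems $W_n\subset Z_n$.

We identify the limits in the usual way. Let $x\in Z_k$, with image $x_n$ in $Z_n$. Each $x_{n+1}(t)$ is equivalent to a direct sum of values of $x$ on a $1/(n+1)$-dense subset of $[0,1]$. So if $x\ne0$, then $x_n$ vanishes nowhere for large $n$, and both limits are simple. By the bound on the slopes, the normalized traces $\tr\,x_n(t)$ converge uniformly in $t$ to a constant $\tau(x)$. Every densely finite lower semicontinuous trace on $Z_n$ or $W_n$ is given by a finite measure on $[0,1]$. Hence every such trace on either limit is a multiple of the bounded trace $\tau$. By the uniqueness theorems of \cite{JS} and \cite{Raz} (see also \cite{Jac}), the limits are $\ZZ$ and $\WW$.

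Let $e_n\in W_n^{**}$ be the open projection of the common ideal of functions vanishing at $0$ and $1$. It is central in $Z_n^{**}$, and $Z_ne_n\subset W_n^{**}$. We have $1-e_n=c_{0,n}+c_{1,n}$, where $c_{0,n}$ and $c_{1,n}$ are the central supports in $Z_n^{**}$ of the irreducible representations $a$ and $b$. Now $c_{0,n}$ is the infimum of a sequence of scalar functions decreasing to the indicator of $\{0\}$. Since $\lambda_j(t)>0$ for $t>0$, their images in $Z_{n+1}$ tend to zero at every $t>0$. Thus $c_{0,n}\le c_{0,n+1}$, and by (\ref{ends}) $c_{0,n}$ is the projection onto the summand $a$ of $R\oplus a$. So a minimal projection $s_0$ of $Z_1c_{0,1}$ stays minimal in each matrix algebra $Z_nc_{0,n}$. Hence $s_0$ is minimal in $\ZZ^{**}$, with central support $\sup_nc_{0,n}$. The same argument applies to $c_{1,n}$.

Therefore $e_n$ decreases to a projection $e\in\WW^{**}$ which is central in $\ZZ^{**}$ and has the required complement there. For $x\in Z_n$ we have $xe=(xe_n)e\in\WW^{**}$. Finally, the complement of $e_n$ in $W_n^{**}$ is the central support of $a|W_n$. These projections increase with $n$, and (\ref{ends}) shows as before that their supremum is the central support of a minimal projection of $\WW^{**}$.
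\end{pf}

We now prove Theorem \ref{C}. The projection $1\otimes e$ lies in $(A\otimes\WW)^{**}$, is central in $(A\otimes\ZZ)^{**}$, and cuts both biduals down to the same algebra. So Lemma \ref{incl} applies with both projections equal to $1\otimes e$. In each bidual the complement of $1\otimes e$ has the form $c(s)$ of Property \ref{A}. Hence
$$
(A\otimes\ZZ,1)\simeq(A\otimes\ZZ,1\otimes e)\simeq(A\otimes\WW,1\otimes e)\simeq(A\otimes\WW,1).
$$
This proves Theorem \ref{C}.

\medskip

Granting Theorems \ref{D} and \ref{E} below, we deduce $1\Rightarrow3$ of Theorem \ref{T}. We have $A\cong A\otimes\ZZ\simeq A\otimes\WW$, and likewise for $B$. It remains to see that $T(A)$ determines $A\otimes\WW$. The algebra $A$ has finite nuclear dimension \cite{CETWW}, so $A\otimes\WW$ is simple, separable, $KK$-contractible and of finite nuclear dimension. If $T(A)$ is empty, then $A$ is purely infinite \cite{Ror2} and $A\otimes\WW\cong\mathcal O_2\otimes\mathcal K$ by the Kirchberg--Phillips theorem \cite{Ror1}. Otherwise $A\otimes\WW$ is stably projectionless. By \cite{EGLN}, stably projectionless algebras with the properties just listed are classified by the cone of densely finite lower semicontinuous traces together with its norm function. For $A\otimes\WW$ this cone consists of the traces $\tau\otimes\tau_\WW$, where $\tau$ is a positive trace on $A$ and $\tau_\WW$ is the tracial state of $\WW$, and the norm is $\tau(1)$. So condition 1 gives $A\otimes\WW\cong B\otimes\WW$, and $A\simeq B$.

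\section{\ref{B} implies \ref{A}}

\begin{theo}\label{D}
Let $A$ be a unital separable simple nuclear $C^*$-algebra of infinite dimension, and let $X$ be $\ZZ$ or $\WW$. If every separable $C^*$-algebra has Property \ref{B}, then $B=A\otimes X$ has Property \ref{A}.
\end{theo}

We start with a test for ampleness. Its proof is the familiar one from absorption theorems of Voiculescu type (compare \cite{EK}).

\begin{lem}\label{test}
Let $r$ be an $E$-point of $D$ with $E$ nuclear. Let $\Sigma$ be a set of states of $D$ such that a self-adjoint $a\in D$ is positive whenever $\psi(a)\ge0$ for all $\psi\in\Sigma$. Suppose that for each $\psi\in\Sigma$ there are $\xi_n\in\Hil_r$ with $\xi_n^*a\xi_n\to\psi(a)r$ for all $a\in D$ and $\eta^*\xi_n\to0$ for all $\eta\in\Hil_r$. Then $r$ is ample.
\end{lem}
\begin{pf}
Let $\mathcal C$ be the set of completely positive $\sigma:D\to E$ for which (\ref{amp}) can always be solved. It is closed under positive multiples and pointwise norm limits. It is closed under sums: choose $\xi_1$ for $\sigma_1$, choose $\xi_2$ for $\sigma_2$ after adding $a\xi_1$ and $a^*\xi_1$ $(a\in\F)$ to $S$, and take $\xi_1+\xi_2$. So by the Hahn--Banach theorem $\mathcal C$ contains $\psi(\cdot)r$ for every positive functional $\psi$. Passing from $\xi$ to $\sum_jx_j\xi e_j$, we see that it contains all maps
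$$
a\mapsto\sum_{i,j=1}^k\psi(x_i^*ax_j)e_i^*e_j\qquad(x_i\in D,\ e_i\in E).
$$
By Stinespring's theorem a completely positive map $D\to M_k$ is a limit of sums of maps $a\mapsto[\psi(x_i^*ax_j)]$. A completely positive map $M_k\to E$ is a sum of maps $[\lambda_{ij}]\mapsto\sum\lambda_{ij}e_i^*e_j$. Thus $\mathcal C$ contains every composition of two such maps. As $E$ is nuclear, it contains all completely positive maps.
\end{pf}

We shall use excision \cite{AAP1} in the following form. If $\psi$ is a pure state of a separable $C^*$-algebra, there is a positive contraction $g$ in the algebra whose powers decrease to the support of $\psi$. The spectral projection $p_\delta$ of $g$ for $(1-\delta,1]$ then satisfies $\|p_\delta(x-\psi(x))p_\delta\|\to0$ as $\delta\to0$, for every $x$ in the algebra.

Let $\om_1,\dots,\om_l$ be inequivalent pure states of $X$ with supports $s_1,\dots,s_l$, and put $s=s_1+\dots+s_l$. We identify $X^{**}$ with $1\otimes X^{**}\subset B^{**}$. Choose a pure state $\om_0$ of $X$ inequivalent to all of these, with support $s_0$. There are mutually orthogonal positive contractions $g_0,\dots,g_l\in X$ with $g_j^m\downarrow s_j$. Indeed, Kadison's transitivity theorem gives a self-adjoint $x\in X$ with $xs_j=(j+1)s_j$, and we multiply the elements given by excision on both sides by disjoint bump functions of $x$.

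By Glimm's theorem $A$ has a factor state $\varphi_0$ which is not of type I. Put $\varphi=\varphi_0\otimes\om_0$; this is a factor state of $B$ which is not of type I. The pure states of $A$ are dense in its state space. So by excision there are non-zero $a_n\in A_+$ whose support projections $p_n$ satisfy $\|p_n(a-\varphi_0(a))p_n\|\to0$ for $a\in A$. As $X$ has no minimal projection, the spectrum of $g_0$ accumulates at $1$. Choose non-zero $k_n\in X_+$, given by functions of $g_0$ whose supports are disjoint and tend to $1$. Let $q_n$ be the support projection of $k_n$, and put
$$
Q_m=\sum_{n\ge m}p_n\otimes q_n\in B^{**}.
$$
Then $Q_m\downarrow0$, $Q_1g_j=0$ for $j\ge1$, and for $b\in B$ and $j\ge1$,
\begin{equation}\label{Q}
\|Q_m(b-\varphi(b))Q_m\|\to0,\qquad\|Q_mbs_j\|\to0.
\end{equation}
To check (\ref{Q}), take $b=a\otimes x$ and put $q^{(m)}=\sum_{n\ge m}q_n$. By excision of $\om_0$, the element $Q_mbQ_m$ is close to $\om_0(x)\sum_{n\ge m}p_nap_n\otimes q_n$, and hence to $\varphi(b)Q_m$. Also $\|Q_mbs_j\|^2\le\|a\|^2\om_j(x^*q^{(m)}x)\to0$.

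Since $X$ has no non-trivial projections, it contains a positive element $y$ with spectrum $[0,1]$. We identify $C_0((0,1])$ with $C^*(y)\subset X$. Fix a compact set $K\subset(0,1)$ consisting of a convergent sequence of distinct points and its limit. Put
$$
E=A\otimes C(K).
$$
The reason for this choice is that $E\oplus A^{\oplus l}\cong E$.

\begin{lem}\label{hom}
There are an open neighbourhood $U\subset(0,1)$ of $K$, functions $f_m\in C_0(U)$ $(m\ge2)$ decreasing to $1_K$ with $f_mf_{m+1}=f_{m+1}$, and an injective $*$-homomorphism $T$ of $J=A\otimes C_0(U)$ into $Q_1B^{**}Q_1$ such that $z_m=T(f_m)$ satisfies
$$
z_m\le Q_{m-1},\qquad T(d)(1-z_m)\in B\quad(d\in J).
$$
\end{lem}
\begin{pf}
Let $\tau$ be the tracial state of $X$ and $\mu$ the measure on $(0,1]$ that it induces. As $A$ is simple and unital, there is an $N_n$ with $1\precsim a_n^{\oplus N_n}$ in the sense of Cuntz. Choose open neighbourhoods $O_n\subset(0,1)$ of $K$, decreasing to $K$, with $N_n\mu(O_n\setminus K)<\tau(q_n)$. The algebra $X$ is $\ZZ$-stable and has strict comparison \cite{Jac,Ror2}. So every positive $\theta\in C_c(O_n\setminus K)$ satisfies $\theta^{\oplus N_n}\precsim k_n$ in $X$, and therefore
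$$
1\otimes\theta\precsim a_n^{\oplus N_n}\otimes\theta\precsim a_n\otimes k_n.
$$

Choose $f_n\in C_c(O_n)$ $(n\ge1)$ with $0\le f_n\le1$, equal to $1$ near $K$, and with $f_nf_{n+1}=f_{n+1}$. Put $h_n=(f_n-f_{n+1})^{1/2}\in C_c(O_n\setminus K)$. Take $\theta$ as above with $\theta h_n=h_n$. There is a $w\in B$ such that $w^*w=(\theta-1/2)_+$ and $ww^*$ lies in the hereditary subalgebra generated by $a_n\otimes k_n$. Then $x_n=\sqrt2\,wh_n\in B$ satisfies
$$
x_n^*x_n=h_n^2,\qquad(p_n\otimes q_n)x_n=x_n.
$$
The $x_n$ have orthogonal ranges. So $V=\sum_nx_n$ converges strongly in $B^{**}$, with $V^*V=f_1-1_K$ and $V1_K=0$.

Let $U=\{f_2>0\}$, so that $f_1=1$ on $U$, and put $T(d)=VdV^*$ for $d\in J$. Since $d$ commutes with the Borel functions of $y$, the map $T$ is a $*$-homomorphism. It is injective because $V^*T(d)V=d(1-1_K)$ and $K$ is nowhere dense. We have $x_nf_m=0$ for $n\le m-2$, which gives $z_m\le Q_{m-1}$. We have $x_n(1-f_m)=0$ for $n>m$, so $T(d)(1-z_m)$ is the finite sum $\sum_{n,k\le m}x_nd(1-f_m)x_k^*$, which lies in $B$.
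\end{pf}

Let $D$ be the $C^*$-algebra generated by $B$ and $T(J)$. It is separable. From now on we regard $D$ as an abstract $C^*$-algebra containing $B$, so that $B^{**}\subset D^{**}$. Its defining embedding into $B^{**}$ extends to a normal homomorphism $\kappa:D^{**}\to B^{**}$, which is the identity on $B^{**}$. Put
$$
r=\inf_mz_m\in D^{**},\qquad c=c(r).
$$
In $T(J)^{**}\cong J^{**}$ the element $r$ is the central projection $1_K$. So $T(J)r$ is a $C^*$-algebra with unit $r$, which we identify with $E$.

\begin{lem}\label{point}
The projection $r$ is an $E$-point of $D$, and $\Hil_r\cong\Hil_\varphi\otimes E$ with $B$ acting by $\pi_\varphi\otimes1$. The hypotheses of Lemma \ref{incl} hold with $f=1$ and $e=1-c$, and $\tilde\psi=\psi\kappa$.
\end{lem}
\begin{pf}
Since $z_mr=r$ and $\kappa(z_m)\le Q_{m-1}$, it follows from (\ref{Q}) that
$$
\|z_mbr-\varphi(b)r\|\to0,\qquad rbr=\varphi(b)r\qquad(b\in B).
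$$
So the closed span $\Hil$ of $BE$ is isomorphic to $\Hil_\varphi\otimes E$. It contains $E$, as one sees by using an approximate unit of $B$. For $d\in J$, $b\in B$ and $e\in E$ we have
$$
T(d)be=T(d)(1-z_m)be+T(d)z_mbe.
$$
The first term lies in $BE$ and the second converges to $\varphi(b)T(d)e\in E$. Hence $\Hil$ is invariant under $D$. Thus $\Hil=\Hil_r$ and $rDr\subset r\Hil\subset E$, so $r$ is an $E$-point.

Let $D^{**}$ act faithfully and normally on a Hilbert space $\mathcal L$. Then $c\mathcal L$ is the closed span of $Br\mathcal L$. So the representation $b\mapsto bc$ of $B$ is a multiple of $\pi_\varphi$.

On the other hand $z_m(1-c)\downarrow0$, so $T(d)(1-c)$ is the strong limit of the elements $T(d)(1-z_m)(1-c)$ of $B(1-c)$. Thus $x\mapsto x(1-c)$ maps $B^{**}$ onto $D^{**}(1-c)$. Since $\kappa(r)=0$, we have $\kappa(c)=0$, and $\kappa$ is the inverse of this map.

Finally let $\chi$ be a state of $D$ with $\psi=\chi|B$ pure. The functional $b\mapsto\chi(bc)$ on $B$ is dominated by $\psi$, hence is a multiple of $\psi$. It is also normal in $\pi_\varphi$, which is a factor representation not of type I. So it vanishes, and $\chi(1-c)=1$.
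\end{pf}

\begin{lem}\label{ample}
For $1\le j\le l$ we have $s_j\le1-c$, and $s_j$ is an $A$-point of $D$, with $A$ identified with $A\otimes s_j$. The points $r,s_1,\dots,s_l$ are ample.
\end{lem}
\begin{pf}
The representation $x\mapsto xc$ of $X$ is a multiple of $\pi_{\om_0}$, so $s_jc=0$. Since $\kappa$ is isometric on $D^{**}(1-c)$, (\ref{Q}) gives $\|z_mbs_j\|\to0$ for $b\in B$. As in the preceding proof, the closure of $Bs_j$ is therefore invariant under $D$. It follows that $s_j$ is an $A$-point of $D$, and that $\Hil_{s_j}$ is the closure of $Bs_j$, which is isomorphic to $A\otimes\Hil_{\om_j}$.

We apply Lemma \ref{test} with $\Sigma=\{\psi\kappa\mid\psi\in P(B)\}$. Every state of $B$ is the barycentre of a probability measure on $P(B)$. For $d$ in the $*$-algebra generated by $B$ and $T(J)$, the element $\kappa(d)$ is the strong limit of a bounded sequence in $B$. By dominated convergence the barycentric formula holds for these $\kappa(d)$, and hence for all of $\kappa(D)$. As $\kappa$ is injective on $D$, the set $\Sigma$ determines positivity.

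Fix $\psi\in P(B)$. It suffices to find, in each of the modules, unit vectors $\xi_n$ with $\eta^*\xi_n\to0$ for all $\eta$ and $\xi_n^*b\xi_n\to\psi(b)1$ for all $b\in B$. Indeed, let $\chi_n$ be any states of the coefficient algebra. Then the states $\chi_n(\xi_n^*\cdot\xi_n)$ of $D$ converge to $\psi\kappa$, since $\psi$ has only one extension. Hence $\xi_n^*d\xi_n\to\psi\kappa(d)1$ in norm for all $d\in D$.

The representation $\pi_\varphi$ is faithful and its range contains no non-zero compact operator. Glimm's lemma gives a weakly null sequence of unit vectors $v_n\in\Hil_\varphi$ whose states converge to $\psi$. For $r$ we take $\xi_n=v_n\otimes1$.

For $s_j$, use excision to choose a non-zero hereditary subalgebra $C\subset B$ whose open projection $p$ makes $\|p(b-\psi(b))p\|$ small for $b$ in a given finite set. By Kirchberg's slice lemma \cite[4.1.9]{Ror1} there is a non-zero $w\in B$ with $ww^*\in C$ and $w^*w=a\otimes x$, where $a\in A_+$ and $x\in X_+$. Write $1=\sum_{i=1}^kt_i^*at_i$ in $A$. Since $\pi_{\om_j}(x)$ is not compact, there are $v_1,\dots,v_k\in\Hil_{\om_j}$ with $\langle\pi_{\om_j}(x)v_i,v_{i'}\rangle=\delta_{ii'}$, and they can be taken in any weak neighbourhood of $0$ with a fixed bound on their norms. Then $\xi=w\sum_it_i\otimes v_i$ is a unit vector with $p\xi=\xi$, and $\eta^*\xi$ can be made small for any finitely many $\eta$. By separability we obtain the required sequence.
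\end{pf}

We can now prove Theorem \ref{D}. The projections $r,s_1,\dots,s_l$ have mutually orthogonal central supports in $D^{**}$. Put $r'=r+s$. The elements $g_1,\dots,g_l$ are orthogonal to each other and to $T(J)$. Hence $z_m+\sum_{j=1}^lg_j^m$ is a sequence of positive contractions decreasing to $r'$, and
$$
T(d)r'=T(d)r,\qquad(a\otimes g_j)r'=a\otimes s_j\qquad(j\ge1).
$$
So $r'$ is an $(E\oplus A^{\oplus l})$-point of $D$. Its module is the direct sum of the modules of $r,s_1,\dots,s_l$, so it is ample. Since $E\oplus A^{\oplus l}\cong E$, Property \ref{B} gives an automorphism of $D$ taking $r$ to $r'$. With Lemma \ref{point} we obtain
$$
(B,1)\simeq(D,1-c(r))\simeq(D,1-c(r'))\simeq(B,1-c(s)).
$$
The last step is the restriction of the first to a direct summand, and there $c(s)$ is taken in $B^{**}$. This proves Theorem \ref{D}.

\section{Property \ref{B} always holds}

\begin{theo}\label{E}
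Every separable $C^*$-algebra $D$ has Property \ref{B}.
\end{theo}

Throughout this section $E$ is nuclear. For an $E$-point $r$ we call $\rho(a)=rar\in E$ its {\em compression}. Unitaries are taken in $D+\C1$. The first part of the next lemma replaces Kadison's transitivity theorem.

\begin{lem}\label{dense}
Let $r$ be an $E$-point of $D$.
\begin{enumerate}
\item If $h\in D^{**}$ is self-adjoint and $h\Hil_r\subset\Hil_r$, there is a net of self-adjoint $d_\lambda\in D$, positive if $h$ is, such that $\|d_\lambda\|\le\|h\|$ and $\|d_\lambda\xi-h\xi\|\to0$ for all $\xi\in\Hil_r$.
\item For a finite set $\F\subset D$ and $\theta>0$ there are $x_1,\dots,x_n\in D$ such that $e=\sum_ix_ix_i^*\le1$, $\|(1-e)r\|<\theta$, and $\|[a,\sum_ix_idx_i^*]\|\le\theta\|d\|$ for $a\in\F$, $d\in D$.
\item If $\xi,\eta\in\Hil_r$ are unit vectors with $\|\xi-\eta\|\le\gamma<1/4$, there are unitaries $u$ with $\|u-1\|\le7\gamma$ and $\|u\xi-\eta\|$ arbitrarily small.
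\end{enumerate}
\end{lem}
\begin{pf}
Let $z_m\downarrow r$ with $z_m\in D$ positive contractions. Given a bounded functional $F$ on $\Hil_r$, define $g\in D^*$ by $g(d)=F(dr)$. Then $g(d)=g(dz_m)\to g(dr)$, so $F$ is the restriction of $g$ to $\Hil_r$. Hence a net in $\Hil_r$ which converges $\sigma$-weakly in $D^{**}$ to an element of $\Hil_r$ converges weakly in the Banach space $\Hil_r$, and suitable convex combinations converge in norm. Applied to a net given by Kaplansky's density theorem, this proves 1.

For 2, note that $rD^{**}r$ is generated by the nuclear algebra $E$. So it is injective, and so is $D^{**}c(r)$. We apply \cite[Lemma 4.2]{KOS}, which rests on Haagerup's work \cite{Haa}, to the representation $a\mapsto ac(r)$. It gives a net $T_\lambda$ in the convex hull of $\{x\otimes x^*\mid x\in D,\ \|x\|\le1\}$ with two properties: $aT_\lambda-T_\lambda a\to0$ in the projective tensor norm for each $a\in D$, and the images $e_\lambda\in D$ of $T_\lambda$ under multiplication satisfy $e_\lambda c(r)\to c(r)$ $\sigma$-weakly. After passing to convex combinations we have $e_\lambda r\to r$ in norm. Take $T_\lambda=\sum_ix_i\otimes x_i^*$ for a large $\lambda$.

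For 3, put $p=\xi\xi^*$, $q=\eta\eta^*$ and $w=\eta\xi^*+(1-q)(1-p)$. Then $\|w-1\|\le2\gamma$, $w\xi=\eta$ and $w^*\eta=\xi$. So the unitary $w|w|^{-1}$ sends $\xi$ to $\eta$ and lies within $4\gamma$ of $1$. It equals $e^{ih}$, where $\|h\|\le7\gamma$ and $h\Hil_r\subset\Hil_r$. Take $u=e^{id_\lambda}$ with $d_\lambda$ as in 1.
\end{pf}

\begin{lem}\label{move}
Let $r$ be an ample $E$-point of $D$ with compression $\rho$. For a finite set $\F\subset D$ and $\eps>0$ there are a finite set $\G\subset D$ and $\delta>0$ with the following property. Suppose that the compression $\sigma$ of another $E$-point satisfies $\|\sigma(a)-\rho(a)\|<\delta$ for $a\in\G$. Then for every finite set $\G'\subset D$ and $\delta'>0$ there is a unitary $u$ with
$$
\|[u,a]\|<\eps\quad(a\in\F),\qquad\|\rho(u^*au)-\sigma(a)\|<\delta'\quad(a\in\G').
$$
If $\F$ is empty, no closeness of $\sigma$ to $\rho$ is needed.
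\end{lem}
\begin{pf}
We may assume that $\F$ lies in the unit ball. Fix $\theta>0$ with $7\sqrt\theta<1/4$ and $\pi\theta+98\sqrt\theta<\eps$. Take $x_1,\dots,x_n$ and $e$ from Lemma \ref{dense}, and put
$$
\G=\{x_ix_j^*\mid1\le i,j\le n\},\qquad\lambda=(\theta/n)^2,\qquad\delta=\lambda\theta/(16n^2).
$$
Let $\sigma,\G',\delta'$ be given. There is a unit vector $\eta\in\Hil_r$ with
\begin{equation}\label{eta}
\|\eta^*a\eta-\sigma(a)\|<\min(\delta,\delta'/2)\quad(a\in\G\cup\G'),\qquad\|ra\eta\|<\delta\quad(a\in\G).
\end{equation}
To see this, take a positive $z\in D$ which acts as the identity on the point defining $\sigma$, so that $\sigma(zaz)=\sigma(a)$ and $\sigma(z^2)=1$. Solve (\ref{amp}) for the elements $zaz$ and $z^2$ and the vectors $za^*r$, and put $\eta=z\xi(\xi^*z^2\xi)^{-1/2}$.

Put $v_i=x_i^*(r-\eta)$ and $w_i=x_i^*(r+\eta)$. By (\ref{eta}) and the hypothesis on $\sigma$ we have $\|v_i^*w_j\|\le4\delta$. Let $t=\sum_iv_iv_i^*$ and $h=t(t+\lambda)^{-1}$. Then $0\le h\le1$, $h\Hil_r\subset\Hil_r$, and
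$$
\|(1-h)v_i\|\le\|(1-h)t^{1/2}\|\le\frac{\sqrt\lambda}2=\frac\theta{2n},\qquad
\|hw_i\|\le\frac{\|tw_i\|}\lambda\le\frac{8n\delta}\lambda=\frac\theta{2n}.
$$
By Lemma \ref{dense} there is a positive contraction $d\in D$ with $\|(1-d)v_i\|<\theta/n$ and $\|dw_i\|<\theta/n$ for all $i$. So $k=\sum_ix_idx_i^*$ satisfies
$$
\|k(r+\eta)\|<\theta,\qquad\|(e-k)(r-\eta)\|<\theta.
$$
We also have $\|(1-e)r\|<\theta$ and $\|(1-e)\eta\|^2\le\|r-\eta^*e\eta\|\le\theta+2n\delta\le2\theta$. Thus $\|(1-k)(r-\eta)\|\le2\theta+\sqrt{2\theta}$. For $u_0=e^{i\pi k}$ the identity
$$
2(u_0r-\eta)=(u_0-1)(r+\eta)+(u_0+1)(r-\eta)
$$
now gives $\|u_0r-\eta\|\le\frac\pi2(3\theta+\sqrt{2\theta})\le7\sqrt\theta$. Moreover $\|[u_0,a]\|\le\pi\theta$ for $a\in\F$.

By Lemma \ref{dense} there is a unitary $u_1$ with $\|u_1-1\|\le49\sqrt\theta$ and with $u_1u_0r$ as close to $\eta$ as we wish. Then $u=u_1u_0$ has the required properties, because $\rho(u^*au)=(ur)^*a(ur)$.

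If $\F$ is empty, use the same argument with $n=1$ and $x_1=1$. The hypothesis on $\sigma$ is then replaced by $r^*r=\eta^*\eta$.
\end{pf}

We now prove Theorem \ref{E} by the intertwining argument of \cite{FKK,KOS}. Let $\rho$ and $\sigma$ be the compressions of the ample $E$-points $r$ and $r'$, and let $(a_k)$ be dense in the unit ball of $D$. We construct inner automorphisms $\alpha_n$ and $\beta_n$. The maps $\rho_n=\rho\alpha_n$ and $\sigma_n=\sigma\beta_n$ are again compressions of ample $E$-points. Once $\alpha_n$ is chosen, let $(\G_n,\delta_n)$ be given by Lemma \ref{move} for
$$
\rho_n,\qquad\{a_k,\alpha_n^{-1}(a_k)\mid k\le n\},\qquad2^{-n}.
$$
Once $\beta_n$ is chosen, define $(\G_n',\delta_n')$ in the same way from $\sigma_n$ and $\beta_n$. We may assume that both finite sets contain $a_1,\dots,a_n$ and that $\delta_n,\delta_n'\le2^{-n}$.

Put $\alpha_1=\mathrm{id}$. By the last assertion of Lemma \ref{move}, choose $\beta_1$ so that $\sigma_1$ is within $\delta_1$ of $\rho_1$ on $\G_1$. Suppose that $\sigma_n$ is within $\delta_n$ of $\rho_n$ on $\G_n$. The lemma, applied to $\rho_n$, gives $\alpha_{n+1}=\alpha_n\Ad u^*$ such that $\rho_{n+1}$ is within $\delta_n'$ of $\sigma_n$ on $\G_n'$. Applied to $\sigma_n$, it then gives $\beta_{n+1}=\beta_n\Ad v^*$ such that $\sigma_{n+1}$ is within $\delta_{n+1}$ of $\rho_{n+1}$ on $\G_{n+1}$.

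For $k\le n$ the commutator estimates give
$$
\|\alpha_{n+1}(a_k)-\alpha_n(a_k)\|<2^{-n},\qquad\|\alpha_{n+1}^{-1}(a_k)-\alpha_n^{-1}(a_k)\|<2^{-n},
$$
and likewise for $\beta_n$. So the two sequences converge pointwise to automorphisms $\alpha_\infty$ and $\beta_\infty$, and $\rho\alpha_\infty=\sigma\beta_\infty$. Thus $\alpha=\beta_\infty\alpha_\infty^{-1}$ satisfies $\sigma\alpha=\rho$. The left ideal $\{a\in D\mid\rho(a^*a)=0\}$ has $\sigma$-weak closure $D^{**}(1-r)$, and similarly for $\sigma$ and $r'$. Hence $\alpha(r)=r'$. This proves Theorem \ref{E}, and with it $1\Rightarrow3$ of Theorem \ref{T}.

\section{Traces}

\begin{theo}\label{F}
Let $A$ and $B$ be unital separable simple nuclear $C^*$-algebras of infinite dimension. If there is a homeomorphism $h:P(A)\to P(B)$ preserving orthogonality in both directions, then $T(A)$ and $T(B)$ are affinely homeomorphic.
\end{theo}

We shall embed $A$ and $B$ in a common algebra and apply the following lemma to each.

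\begin{lem}\label{trace}
Let $A\subset D$ be a unital inclusion of separable $C^*$-algebras with $A$ nuclear. Suppose that each $\om\in P(A)$ has a unique extension to a state $\tilde\om$ of $D$, and that $\pi_{\tilde\om}|A$ is irreducible. Then restriction is an affine homeomorphism of $T(D)$ onto $T(A)$.
\end{lem}
\begin{pf}
By compactness it suffices to show that each $\tau\in T(A)$ has exactly one tracial extension. Let $M=\pi_\tau(A)''$. As $M$ is injective, $\pi_\tau$ extends to a unital completely positive map $\Phi:D\to M$. We claim that $\Phi$ is unique and multiplicative.

Let $\Phi'$ be another such extension. Let $y$ be either $\Phi(d)-\Phi'(d)$ with $d\in D$ self-adjoint, or $\Phi(d^*d)-\Phi(d)^*\Phi(d)$ with $d\in D$ arbitrary. We must show that $y=0$. Let $C$ be the separable $C^*$-algebra generated by $\Phi(D)$ and $\Phi'(D)$.

First let $\chi$ be a state of $C$ such that $\om=\chi\pi_\tau$ is pure. Then $\chi\Phi=\chi\Phi'=\tilde\om$, so $\chi(y)=0$ in the first case. In the second case, Kadison's transitivity theorem gives an $a\in A$ with $\tilde\om((d-a)^*(d-a))=0$. Since $A$ lies in the multiplicative domain of $\Phi$, replacing $d$ by $d-a$ does not change $y$. So again $0\le\chi(y)\le\tilde\om((d-a)^*(d-a))=0$.

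Now take a maximal abelian subalgebra $L^\infty(\Omega,\mu)$ of $M$ containing $y$, with trace-preserving expectation $\mathcal E$. For almost all $t\in\Omega$ the formula $\chi_t(x)=\mathcal E(x)(t)$ defines a state of $C$. The states $\chi_t\pi_\tau$ are the components of $\tau$ in the disintegration of $\pi_\tau$ over the right action of $L^\infty(\Omega,\mu)$, which is maximal abelian in $M'$. By Mautner's theorem \cite[8.5.1]{Dix} almost all of them are pure. Hence $y(t)=\chi_t(y)=0$ almost everywhere, which proves the claim.

It follows that $\tau\Phi$ is a trace on $D$ extending $\tau$. If $\tau'$ is any tracial extension, identify $M$ with $\pi_{\tau'}(A)''$ and compose $\pi_{\tau'}$ with the trace-preserving expectation of $\pi_{\tau'}(D)''$ onto $M$. The resulting map must be $\Phi$, so $\tau'=\tau\Phi$.
\end{pf}

We now prove Theorem \ref{F}. Two pure states are equivalent exactly when some pure state is orthogonal to neither. So $h$ maps equivalence classes onto equivalence classes. By Uhlhorn's theorem \cite{Uhl} it is induced on each class by a unitary or an antiunitary operator. Embed $A$ in $\mathcal N=\prod_\pi\mathcal B(\Hil_\pi)$, where $\pi$ runs over the classes of irreducible representations, and regard $P(A)$ as a set of vector states of $\mathcal N$. We obtain a linear $*$-preserving map $\iota:B\to\mathcal N$ with
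$$
\om(\iota(b))=h(\om)(b)\qquad(\om\in P(A),\ b\in B).
$$
Each component of $\iota$ is a homomorphism or an antihomomorphism. Let $D$ be the $C^*$-algebra generated by $A$ and $\iota(B)$.

We show that each $\om\in P(A)$ has a unique state extension to $D$; the argument is of the kind used in \cite{AS}. The extensions form a closed face, so it suffices to consider a pure extension $\chi$. By \cite[3.4.1]{Dix}, $\chi$ is the limit on $D$ of a net $\om_\lambda\in P(A)$, and then $\om_\lambda\to\om$ in $P(A)$. Let $x=\iota(b)$ with $b$ self-adjoint, so that $x^2=\iota(b^2)$. The continuity of $h$ gives
$$
\chi(u^*x^ku)=\om(u^*x^ku)\qquad(k=1,2)
$$
for every unitary $u\in A$. Let $P$ be the projection of $\Hil_\chi$ onto the subspace $\Hil_\om$ generated by $A$ from the cyclic vector. The unitaries of $A$ act transitively on the unit vectors of $\Hil_\om$. Hence $P\pi_\chi(x)^kP=x_\om^k$ for $k=1,2$, where $x_\om$ is the component of $x$ on $\Hil_\om$. It follows that $P$ commutes with $\pi_\chi(x)$ and that $\pi_\chi(x)P=x_\om$. So $\chi=\om$ on $D$, as claimed. As in Lemma \ref{incl}, the function $\om\mapsto\om(d)$ is therefore continuous on $P(A)$ for every $d\in D$.

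Put $\varepsilon(\om)=1$ or $-1$ according as the component of $\iota$ at $\om$ is a homomorphism or an antihomomorphism. Then
$$
\om([\iota(b_1),\iota(b_2)])=\varepsilon(\om)\,h(\om)([b_1,b_2])\qquad(b_1,b_2\in B).
$$
No pure state of $B$ is tracial, so this identity shows that $\varepsilon$ is locally constant. It is constant on each equivalence class, and each class is dense in $P(A)$ because $A$ is simple. So $\varepsilon$ is constant. Replacing $B$ by its opposite algebra if necessary, which changes neither its pure states nor its traces, we may assume that $\iota$ is a unital embedding.

The roles of $A$ and $B$ in $D$ are now symmetric, and both inclusions satisfy the hypotheses of Lemma \ref{trace}. Hence $T(A)\cong T(D)\cong T(B)$. This proves Theorem \ref{F} and completes the proof of Theorem \ref{T}.

\small
\begin{thebibliography}{99}
\bibitem{AAP1} C.A. Akemann, J. Anderson, and G.K. Pedersen, Excising states of $C^*$-algebras, Canad. J. Math. 38 (1986), 1239--1260.
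\bibitem{AAP2} C.A. Akemann, J. Anderson, and G.K. Pedersen, Diffuse sequences and perfect $C^*$-algebras, Trans. Amer. Math. Soc. 298 (1986), 747--762.
\bibitem{AS} C.A. Akemann and F.W. Shultz, Perfect $C^*$-algebras, Mem. Amer. Math. Soc. 55 (1985), no. 326.
\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White, and W. Winter, Nuclear dimension of simple $C^*$-algebras, Invent. Math. 224 (2021), 245--290.
\bibitem{Dix} J. Dixmier, {\em $C^*$-algebras}, North-Holland, 1977.
\bibitem{Ell} G.A. Elliott, The Mackey--Borel structure on the spectrum of an approximately finite-dimensional separable $C^*$-algebra, Trans. Amer. Math. Soc. 233 (1977), 59--68.
\bibitem{EGLN} G.A. Elliott, G. Gong, H. Lin, and Z. Niu, The classification of simple separable KK-contractible $C^*$-algebras with finite nuclear dimension, J. Geom. Phys. 158 (2020), 103861.
\bibitem{EK} G.A. Elliott and D. Kucerovsky, An abstract Voiculescu--Brown--Douglas--Fillmore absorption theorem, Pacific J. Math. 198 (2001), 385--409.
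\bibitem{FKK} H. Futamura, N. Kataoka, and A. Kishimoto, Homogeneity of the pure state space for separable $C^*$-algebras, Internat. J. Math. 12 (2001), 813--845.
\bibitem{GPS} T. Giordano, I.F. Putnam, and C.F. Skau, Topological orbit equivalence and $C^*$-crossed products, J. reine angew. Math. 469 (1995), 51--111.
\bibitem{GPS2} T. Giordano, I.F. Putnam, and C.F. Skau, Affable equivalence relations and orbit structure of Cantor dynamical systems, Ergodic Theory Dynam. Systems 24 (2004), 441--475.
\bibitem{Haa} U. Haagerup, All nuclear $C^*$-algebras are amenable, Invent. Math. 74 (1983), 305--319.
\bibitem{Jac} B. Jacelon, A simple, monotracial, stably projectionless $C^*$-algebra, J. London Math. Soc. 87 (2013), 365--383.
\bibitem{JS} X. Jiang and H. Su, On a simple unital projectionless $C^*$-algebra, Amer. J. Math. 121 (1999), 359--413.
\bibitem{KOS} A. Kishimoto, N. Ozawa, and S. Sakai, Homogeneity of the pure state space of a separable $C^*$-algebra, Canad. Math. Bull. 46 (2003), 365--372; arXiv:math/0110152.
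\bibitem{Lup} M. Lupini, Solution to Dixmier's problem about spectra of $C^*$-algebras, arXiv:2609.26319.
\bibitem{Pow} R.T. Powers, Representations of uniformly hyperfinite algebras and their associated von Neumann rings, Ann. of Math. 86 (1967), 138--171.
\bibitem{Raz} S. Razak, On the classification of simple stably projectionless $C^*$-algebras, Canad. J. Math. 54 (2002), 138--224.
\bibitem{Ror1} M. R\o rdam, {\em Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.
\bibitem{Ror2} M. R\o rdam, The stable and the real rank of $\ZZ$-absorbing $C^*$-algebras, Internat. J. Math. 15 (2004), 1065--1084.
\bibitem{Shu} F.W. Shultz, Pure states as a dual object for $C^*$-algebras, Comm. Math. Phys. 82 (1982), 497--509.
\bibitem{Uhl} U. Uhlhorn, Representation of symmetry transformations in quantum mechanics, Ark. Fys. 23 (1963), 307--340.
\end{thebibliography}
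\end{document}
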